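\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Cn}{\mathbb C^n}
\newcommand{\sn}{\mathbf S^n}
\newcommand{\bn}{\mathbf B^{n+1}}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\sW}{\mathscr W}
\newcommand{\hol}{\mathcal O}
\newcommand{\eps}{\varepsilon}
\newcommand{\Om}{\Omega}
\newcommand{\bdy}{\partial}
\newcommand{\cdisc}{\overline\Delta}
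\newcommand{\id}{\mathbf I}
\newcommand{\rea}{\operatorname{Re}}
\newcommand{\ima}{\operatorname{Im}}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\diam}{\operatorname{diam}}

\title[Hulls of $n$-spheres in $\Cn$]{Hulls of $n$-spheres in $\Cn$: sharp stability and a counterexample to the global Bishop conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\sn$ be the unit sphere of $\C\times\R^{n-1}$. We show that the polynomially convex hull of every $\cC^2$-small perturbation $S\subset\Cn$ of $\sn$ is an $(n+1)$-ball foliated by analytic discs, and that this ball is the envelope of holomorphy of $S$. It is $\cC^k$-smooth up to its boundary when $S$ is $\cC^{2k}$-smooth. Both the norm and the loss of derivatives are sharp. This removes the analyticity hypotheses from a theorem of Gupta and Wawrzyniak. We also describe the polynomial hull of any graph of slope less than one over the boundary of a convex domain. Finally, for each $n\geq3$ we exhibit a real algebraic $n$-sphere in a strongly convex boundary that has only nondegenerate elliptic complex tangents and bounds no Levi-flat manifold. This disproves a conjecture of Huang.
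\end{abstract}
\maketitle

\section{Introduction}

\subsection{Motivation and statement of results}
Two hulls of a compact set $S\subset\Cn$ concern us. The \emph{polynomially convex hull} $\widehat S$ consists of the points $p$ with $|P(p)|\le\max_S|P|$ for all holomorphic polynomials $P$. The \emph{envelope of holomorphy} $\widetilde S$ is the spectrum of the algebra $\hol(S)$ of germs of holomorphic functions on $S$. If $M\supset S$ is polynomially convex and the restriction map $\hol(M)\to\hol(S)$ is bijective, then $\widetilde S=M$.

Suppose that $S$ is a real $n$-manifold. Bishop \cite{Bi} found that a nondegenerate elliptic complex tangent of $S$ gives rise to small analytic discs attached to $S$. By the work of Kenig--Webster \cite{KW} and Huang \cite{Hu}, these discs fill an $(n+1)$-manifold with boundary, which is smooth or real analytic when $S$ is. For $n=2$ there is also a global theory. Bedford \cite{Be} treated perturbations of the round sphere, and Bedford--Gaveau \cite{BG} filled spheres with two elliptic points in strongly pseudoconvex boundaries. Shcherbina \cite{Sh} proved that the polynomial hull of any continuous graph over the boundary of a strictly convex domain in $\C\times\R$ is a graph foliated by discs. For higher dimensions, the following statement is recorded in \cite[Conjecture~1.1]{GW}, where it is attributed to Huang.

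\begin{conjecture}\label{conj}
Let $n\ge3$. If a smooth compact $n$-manifold $S\subset\Cn$ lies in the boundary of a smoothly bounded strongly pseudoconvex domain, and all its complex tangents are nondegenerate and elliptic, then $S$ is the smooth boundary of a smooth Levi-flat manifold, and this manifold is $\widetilde S$.
\end{conjecture}

To our knowledge, the strongest result in this direction is that of Gupta and Wawrzyniak \cite{GW}, which builds on Alexander \cite{Al}. Let $\bn$ be the closed unit ball of $\C\times\R^{n-1}\subset\Cn$, and let $\sn$ be its boundary. They show that a $\cC^3$-small perturbation of $\sn$ of class $\cC^{3k+7}$, with $k$ large, bounds a $\cC^k$-smooth ball foliated by discs. They identify this ball with the two hulls only when the perturbation is real analytic and its complexification is small on a fixed complex neighborhood, and they leave open whether this is needed. Our first theorem shows that it is not.

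\begin{theorem}\label{thm_main}
Let $n\geq2$. There are $\eps_0,C>0$, depending only on $n$, with the following property. Let $\psi\in\cC^2(\sn;\Cn)$ satisfy $\|\psi\|_{\cC^2}\le\eps_0$, and put $S=(\id+\psi)(\sn)$ and $M=\widehat S$. Then:
\begin{enumerate}
\item $M$ is a $\cC^1$-smooth manifold with boundary $S$, and $\id+\psi$ extends to a $\cC^1$-diffeomorphism $j:\bn\to M$ with $\|j-\id\|_{\cC^1}\le C\|\psi\|_{\cC^2}$.
\item The complement in $M$ of the CR singularities of $S$ is foliated by an $(n-1)$-parameter family of closed embedded analytic discs attached to $S$. The image of any nonconstant analytic disc attached to $S$ is one of these.
\item The restriction map $\hol(M)\to\hol(S)$ is bijective. Thus $M=\widehat S=\widetilde S$.
\item If $\psi\in\cC^{2k}$, $1\le k\le\infty$, then $M$ and $j$ are $\cC^k$-smooth up to the boundary.
\item If $\psi$ is real analytic, then $M$ is real analytic up to its boundary.
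\end{enumerate}
\end{theorem}

The polynomial hull can be found under a hypothesis that is not perturbative. Put $m=n-1$ and write points of $\Cn$ as $(z,w)\in\C\times\C^m$, with $w=x+iy$. The \emph{graph} of an $\R^m$-valued map $h$ on a subset of $\C\times\R^m$ is the set of points $(z,x+ih(z,x))$.

\begin{theorem}\label{thm_slope}
Let $\Om\subset\C\times\R^m$ be a bounded convex domain, and let $S$ be the graph of a continuous map $h:\bdy\Om\to\R^m$. Suppose that there are $\kappa\in(0,1)$ and $K>0$ such that
\begin{equation}\label{eq_slope}
|y-y'|^2\le\kappa^2|x-x'|^2+K^2|z-z'|^2
\end{equation}
whenever $(z,w)\in S$ and $(z',w')$ is in the convex hull of $S$. Then $\widehat S$ is the graph of a map $H:\overline\Om\to\R^m$, and any two of its points satisfy \eqref{eq_slope}. Moreover, $\widehat S\setminus S$ is topologically foliated by complex curves, and every holomorphic map from a disc to $\widehat S\setminus S$ has its image in a leaf.
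\end{theorem}

Condition \eqref{eq_slope} is a vector-valued form of the classical bounded slope condition. We do not claim that the leaves are discs, or that $\widehat S=\widetilde S$, in this generality. Beyond small perturbations, Conjecture~\ref{conj} is false. Totally real tori violate it for the trivial reason that they have no complex tangents. The following example is a sphere with the same complex tangents as $\sn$.

\begin{theorem}\label{thm_counter}
Let $n\ge3$, and let $S_\tau\subset\Cn$ be the $n$-sphere defined by
\[
|z|^2+|x|^2=1,\qquad y_1+iy_2=i\tau z^{10}(x_1-ix_2),\qquad y_3=\dots=y_m=0.
\]
\begin{enumerate}
\item For $0\le\tau\le1.01$, $S_\tau$ lies in the boundary of a smoothly bounded strongly convex domain. Its CR singular set is $S_\tau\cap\{z=0\}$, and consists of nondegenerate elliptic points.
\item $\widehat{S_1}$ contains no compact $\cC^1$-smooth submanifold with boundary $S_1$. Furthermore, $S_1$ bounds no compact Levi-flat manifold, even an immersed one of class $\cC^1$.
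\end{enumerate}
\end{theorem}

Lastly, the hypotheses of the two positive results are sharp.

\begin{prop}\label{prop_sharp}
Let $0<\alpha<1$.
\begin{enumerate}
\item There are smooth $\psi$, arbitrarily small in $\cC^{1,\alpha}$, for which the polynomial hull of $(\id+\psi)(\sn)$ contains a manifold of dimension $n+2$.
\item For $k\ge2$ there are $\psi\in\cC^{2k-1,\alpha}$, arbitrarily small in $\cC^2$, for which $M$ is not $\cC^k$-smooth up to its boundary.
\item For $n\geq3$ and every $\kappa>1$, there is a smooth graph over $\sn$ that satisfies the hypothesis \eqref{eq_slope} for some $K$ and whose polynomial hull is not a graph.
\end{enumerate}
\end{prop}

A loss of half the derivatives was recently obtained by Guilfoyle and Klingenberg \cite{GK} for surfaces near an elliptic point with nonzero Bishop invariant. An example showing that such a loss must occur is in \cite{Hu}. Complex foliations of continuous graphs over domains in $\C^d\times\R$ are studied by Pawlaschyk and Shcherbina \cite{PS}.

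Our proof reverses the order of \cite{GW}: we find the hull first and the discs afterwards. A maximum principle for pairs of points shows that $\widehat S$ is a graph, and a topological argument shows that its base is all of $\overline\Om$. The polynomial $\sum w_l^2$ replaces the ordering of the $y$-axis that is available when $n=2$. Its use for Lipschitz graphs goes back to H\"ormander and Wermer \cite{HW}. The maximum principle for pairs is in essence a case of S\l odkowski's theorem on products of local maximum sets \cite{Sl}; we give a short proof by doubling variables. The discs are then obtained from Bishop's equation \cite{Bi}, after a rescaling that makes all of them of unit size. For the regularity at the CR singularities we use formal flattening, an idea taken from \cite{KW}.

\subsection{Plan of the paper}
Section~\ref{sec_prelim} fixes notation and lists the results we quote. Theorem~\ref{thm_slope} is proved in Section~\ref{sec_hull}. The discs are constructed in Section~\ref{sec_discs}, and the proof of Theorem~\ref{thm_main} is completed in Section~\ref{sec_main}. Section~\ref{sec_counter} contains the proofs of Theorem~\ref{thm_counter} and Proposition~\ref{prop_sharp}.

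\section{Notation and other preliminaries}\label{sec_prelim}

\subsection{Notation}
We use the following throughout.
\begin{itemize}
\item $\Delta$ is the unit disc. An analytic disc \emph{attached to} $S$ is a continuous map $\cdisc\to\Cn$, holomorphic on $\Delta$, that sends $\bdy\Delta$ into $S$. Its image lies in $\widehat S$.
\item $\Pi(z,w)=(z,x)$, and the dot denotes the bilinear product on $\C^m$. We put $Q(w)=w\cdot w$, so that $\rea Q(w)=|x|^2-|y|^2$.
\item $\Sing S$ is the set of points at which the tangent space of $S$ contains a complex line.
\item $\cH$ is the Hilbert transform on $\bdy\Delta$, normalized by $\cH1=0$, and $\cJ=\id+i\cH$. For real $u$, $\cJ u$ extends holomorphically to $\Delta$. The norm of $\cH$ on $L^2$ is $1$.
\item $\sW$ is the Sobolev space $W^{1,2}(\bdy\Delta)$, with scalar or vector values.
\end{itemize}
The space $\sW$ is a Banach algebra of continuous functions on which $\cH$ is bounded. We need a standard consequence of the chain rule. If $G$ is of class $\cC^{l+1}$, then $u\mapsto G\circ u$ is of class $\cC^l$ on $\sW$, and on bounded sets its derivatives of order at most $l$ are $O(\|G\|_{\cC^{l+1}})$. This map is real analytic near $u$ if $G$ is real analytic near the range of $u$.

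We also use invariance of domain in the following form. A continuous injection between manifolds with boundary of the same dimension is open if it sends boundary into boundary.

\subsection{Quoted results}

\begin{thmx}[Rossi \cite{Ro}, Browder \cite{Br}]\label{thm_RB}
Let $S\subset\Cn$ be compact.
\begin{enumerate}
\item[(a)] If $\phi$ is $\cC^2$-smooth and strictly plurisubharmonic near $p\in\widehat S\setminus S$, then $\phi|_{\widehat S}$ has no local maximum at $p$.
\item[(b)] The \v Cech cohomology group $\check H^n(\widehat S;\C)$ vanishes.
\end{enumerate}
\end{thmx}

Part (a) is the local maximum modulus principle, applied to the exponential of the Levi polynomial of $\phi$.

Let $O\subset\R^N$ be locally compact. Call a symmetric matrix $B$ \emph{admissible} for $O$ if there are $p\in O$ and a linear form $\xi$ such that
\[
\xi(q-p)+\tfrac12B(q-p,q-p)\ge-o(|q-p|^2)\qquad\text{as } O\ni q\to p.
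\]
The next statement is the theorem on sums, applied to two copies of the zero function on $O$.

\begin{thmx}[{\cite[Theorem 3.2]{CIL}}]\label{thm_CIL}
Let $\varphi\in\cC^2(\R^N\times\R^N)$. Suppose that $\varphi|_{O\times O}$ has a local minimum at a point where the Hessian of $\varphi$ is $A$. For each $\delta>0$ there are $B_1,B_2$, each a limit of admissible matrices, with $B_1\oplus B_2\le A+\delta A^2$.
\end{thmx}

The last result is used only for part (5) of Theorem~\ref{thm_main}.

\begin{thmx}[Huang \cite{Hu}]\label{thm_Hu}
Let $p$ be a nondegenerate elliptic CR singularity of a real analytic $n$-manifold $S\subset\Cn$. There is a real analytic $(n+1)$-manifold with boundary whose boundary is a neighborhood of $p$ in $S$, and whose interior is covered by analytic discs attached to $S$.
\end{thmx}

\subsection{The CR singularities of a graph}
Let $\rho$ and $h$ be $\cC^2$-smooth on $\C\times\R^m$, with values in $\R$ and $\R^m$. Let $S$ be the graph of $h$ over the regular level set $\{\rho=0\}$, and assume that the matrix $\id-ih_x$ is invertible everywhere. The complex line $\{\dot w=\ell\dot z\}$ is tangent to the full graph of $h$ exactly when $-i\ell=2h_z+h_x\ell$, and no complex line in $\{\dot z=0\}$ is tangent to it. So each tangent space of the full graph contains exactly one complex line. On this line $d\rho=\rea(\lambda\dot z)$, where
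\begin{equation}\label{eq_lambda}
\ell=2i(\id-ih_x)^{-1}h_z,\qquad \lambda=2\rho_z+\rho_x\cdot\ell .
\end{equation}
Hence $\Sing S$ is the part of $S$ lying over $\{\lambda=0\}$.

\section{The polynomial hull of a graph}\label{sec_hull}

In this section $S$ satisfies the hypotheses of Theorem~\ref{thm_slope}, and $M=\widehat S$. Note that $M$ lies in the convex hull of $S$.

\subsection{The hull is a graph}

\begin{lemma}\label{lem_two}
Any two points of $M$ satisfy \eqref{eq_slope}.
\end{lemma}

\begin{proof}
For $p=(z,w)$ and $p'=(z',w')$, put
\[
u(p,p')=|y-y'|^2-\kappa^2|x-x'|^2=-\rea Q(w-w')+(1-\kappa^2)|x-x'|^2 .
\]
This function is plurisubharmonic on $\C^{2n}$. Suppose that, for some $d\in\C$, we have $u>K^2|d|^2$ somewhere on the compact set $\Gamma=\{(p,p')\in M\times M:z-z'=d\}$. By hypothesis, $u\le K^2|d|^2$ at the points of $\Gamma$ with $p\in S$ or $p'\in S$. Let $O=M\setminus S$. For small $\eta>0$, all maximum points on $\Gamma$ of
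\[
\phi=u+\eta(|p|^2+|p'|^2)
\]
therefore lie in $O\times O$. As $N\to\infty$, the minimum points of $\varphi=N|z-z'-d|^2-\phi$ on $M\times M$ accumulate only at these points. So we can fix $N$ such that $\varphi$ attains its minimum over $M\times M$ in $O\times O$. Let $A$ be the real Hessian of $\varphi$ there.

For a real symmetric form $B$, put $\cL_B(v)=B(v,v)+B(iv,iv)$. Then $\cL_A$ is negative definite on the complex hyperplane $L=\{z=z'\}$. Choose $\delta>0$ so that the same holds for $\cL_{A+\delta A^2}$, and let $B_1,B_2$ be given by Theorem~\ref{thm_CIL}.

If $B$ is admissible for $O$, then $\cL_B$ is not negative definite. Otherwise, for small $\eta'>0$, the function
\[
q\mapsto-\xi(q-p)-\tfrac12B(q-p,q-p)-\eta'|q-p|^2
\]
would be strictly plurisubharmonic with a local maximum on $O$, contrary to Theorem~\ref{thm_RB}(a). Passing to the limit, we find unit vectors $v_1,v_2$ with $\cL_{B_1}(v_1)\ge0$ and $\cL_{B_2}(v_2)\ge0$. Then $\cL_{B_1\oplus B_2}\geq0$ on the complex plane $\C v_1\oplus\C v_2$. This plane contains a nonzero vector of $L$, which contradicts $B_1\oplus B_2\le A+\delta A^2$.
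\end{proof}

By the lemma, $\Pi$ is injective on $M$. We have $\bdy\Om\subset\Pi(M)\subset\overline\Om$. If a point of $\Om$ were missing from $\Pi(M)$, radial projection from it would give a retraction of $M$ onto the $n$-sphere $S$. This is impossible by Theorem~\ref{thm_RB}(b). Thus $M$ is the graph of a Lipschitz map $H:\overline\Om\to\R^m$ extending $h$.

\subsection{Existence and uniqueness of the foliation}
Fix $(z_0,x_0)\in\Om$ and $r_0>0$ such that $\Om$ contains $\{|z-z_0|\le r_0,\ |x-x_0|\le r_0\}$. Let $H^*(z,x)=H(z,x^*)$, where $x^*$ is the point of $\{|x-x_0|\le r_0\}$ nearest to $x$. For $0<r<r_0$ and $|t-x_0|<r_0/2$, consider the equation
\[
x=t-\cH\big[H^*(z_0+r\zeta,x)\big],\qquad x\in L^2(\bdy\Delta;\R^m),
\]
where $\bdy\Delta$ has total mass one. Its right side is a contraction with constant $\kappa$, so there is a unique solution. The rotated function $x^\vartheta(\zeta)=x(e^{i\vartheta}\zeta)$ satisfies
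\[
\|x^\vartheta-x\|_2^2\le\kappa^2\|x^\vartheta-x\|_2^2+K^2r^2\vartheta^2 .
\]
Hence $x\in\sW$, and its derivative has $L^2$-norm at most $Kr(1-\kappa^2)^{-1/2}$. Since $x$ has mean $t$, we get $\sup|x-t|<r_0/2$ once $r$ is small, independently of $t$. Then $H^*$ may be replaced by $H$ in the equation. It follows that $x+iH(z_0+r\zeta,x)$ is the boundary value of a holomorphic map $f_t$ on $\{|z-z_0|<r\}$ with $\rea f_t(z_0)=t$. The graph of $f_t$ has its boundary in $M$, so it lies in $\widehat M=M$.

By Lemma~\ref{lem_two}, the harmonic function $\rea Q(f_t-f_{t'})$ satisfies
\[
(1-\kappa^2)|\rea(f_t-f_{t'})|^2\le\rea Q(f_t-f_{t'})\le|\rea(f_t-f_{t'})|^2 .
\]
Harnack's inequality shows that $|\rea(f_t-f_{t'})(z)|$ is comparable to $|t-t'|$ for $|z-z_0|<r/2$. So $(z,t)\mapsto(z,\rea f_t(z))$ is continuous and injective there, and hence a homeomorphism onto a neighborhood of $(z_0,x_0)$. This gives a foliation chart.

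Now let $F=(F_0,F')$ be a holomorphic map from a neighborhood of $0\in\C$ into $M$, with $F(0)=(z_1,f_t(z_1))$ and $|z_1-z_0|<r$. By Lemma~\ref{lem_two}, the harmonic function $\rea Q(F'-f_t\circ F_0)$ is nonnegative near $0$. It vanishes at $0$, and so it vanishes near $0$. The lemma then gives $F'=f_t\circ F_0$ near $0$. Thus the charts are compatible, and every holomorphic disc in $M\setminus S$ lies in a leaf. Theorem~\ref{thm_slope} is proved.\qed

\section{Away from the CR singularities}\label{sec_discs}

In this section and the next, $\psi$, $S$ and $M$ are as in Theorem~\ref{thm_main}, and $\Sigma=\Sing S$. We assume that $\eps=\|\psi\|_{\cC^2}$ is small. The constants in $O(\eps)$ depend only on $n$.

\subsection{The perturbed sphere as a graph}\label{subsec_graph}
Extend $\psi$ to $\C\times\R^m$ as $\chi(|a|)\psi(a/|a|)$, where $\chi$ is a fixed cutoff function supported in $(1/2,2)$ and equal to $1$ near $1$. Then $\Theta=\id+\Pi\circ\psi$ is a diffeomorphism of $\C\times\R^m$. Put
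\[
\rho=|\Theta^{-1}|^2-1,\qquad h=y\circ\psi\circ\Theta^{-1},\qquad\Om=\{\rho<0\}.
\]
Then $S$ is the graph of $h$ over $\bdy\Om$. The maps $h$ and $\rho-(|z|^2+|x|^2-1)$ have compact support and are $O(\eps)$ in $\cC^2$. They are as smooth as $\psi$, and are real analytic near $\bdy\Om$ if $\psi$ is real analytic.

Since $D^2\rho\ge\id$, the domain $\Om$ is convex, and $|a'-a|^2\le-2D\rho(a)(a'-a)$ for $a,a'\in\bdy\Om$. Fix $a\in\bdy\Om$. By Taylor's formula,
\begin{equation}\label{eq_barrier}
|y'-h(a)-Dh(a)(a'-a)|\le-C\eps\,D\rho(a)(a'-a)
\end{equation}
for every point $(a',y')$ of $S$. This inequality defines a convex set, so it holds on the convex hull of $S$. Hence \eqref{eq_slope} holds with $\kappa,K=O(\eps)$. By Theorem~\ref{thm_slope}, $M$ is the graph of a map $H:\overline\Om\to\R^m$ with Lipschitz constant $O(\eps)$.

The function $\lambda$ in \eqref{eq_lambda} is $2\bar z+O(\eps)$ in $\cC^1$. Its zero set is therefore a graph $\{z=c(x)\}$ with $\|c\|_{\cC^1}=O(\eps)$. Put
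\[
b_t=(c(t),t),\qquad B=\{t\in\R^m:\rho(b_t)<0\},\qquad r=r(t)=\sqrt{-\rho(b_t)}\quad(t\in B).
\]
Since $\rho(b_t)=|t|^2-1+O(\eps)$ in $\cC^1$, the set $B$ is a star-shaped domain close to the unit ball. Also, $\Pi(\Sigma)=\{b_t:t\in\bdy B\}$. For $t\in B$, let $o_t$ be the point of $M$ over $b_t$.

\subsection{Rescaling}
For $t\in B$, let $\ell=\ell(b_t)$ and $T=h_x(b_t)$. Both are $O(\eps)$. Writing $W=X+iY\in\C^m$, define the complex affine map
\[
A_t(Z,W)=\big(c(t)+rZ,\ t+ih(b_t)+r\ell Z+r^2(\id+iT)W\big).
\]
Then
\begin{equation}\label{eq_Lambda}
\Pi A_t(Z,W)=b_t+\Lambda_t(Z,X-TY),\qquad \Lambda_t(Z,X)=\big(rZ,\ r\rea(\ell Z)+r^2X\big).
\end{equation}
The linear part of $A_t$ is $O(r)$, and $\Lambda_t^{-1}=O(r^{-2})$. Put $\cK=\{|Z|\le2,\ |W|\le1\}$ and $R_t(X)=1-2t\cdot X-r^2|X|^2$.

\begin{lemma}\label{lem_rescale}
In $\cK$, the set $A_t^{-1}(S)$ is given by equations
\[
|Z|^2=R_t(X)+E_0(Z,W),\qquad Y=E(Z,W),
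\]
where $E_0$ and $E$ are $O(\eps)$ in $\cC^2(\cK)$. If $\psi\in\cC^l$, their $\cC^l$-norms are bounded independently of $t$. If $\psi$ is real analytic, they are real analytic near $A_t^{-1}(S)$.
\end{lemma}

\begin{proof}
For a function $g$ on $\C\times\R^m$, let $g^\sharp$ be $r^{-2}$ times its first order Taylor remainder at $b_t$, composed with $\Pi A_t$. Since the linear part of $A_t$ is $O(r)$, we have $\|g^\sharp\|_{\cC^l(\cK)}\le C_l\|g\|_{\cC^l}$ for $l\ge2$. By the definition of $\ell$,
\[
r^{-2}(y-h)\circ A_t=(\id+T^2)Y-h^\sharp .
\]
Since $\lambda(b_t)=0$,
\[
r^{-2}\rho\circ\Pi A_t=-1+\rho_x(b_t)\cdot(X-TY)+\rho^\sharp .
\]
Here $\rho_x(b_t)=2t+O(\eps)$, and $\rho^\sharp=|Z|^2+r^2|X|^2+O(\eps)$ in $\cC^2(\cK)$. The claims follow.
\end{proof}

\subsection{Construction of the discs}
Let $V=\{s\in\R^m:|s|<1/10\}$ and $\Phi_t^0(\zeta,s)=(\sqrt{R_t(s)}\,\zeta,s)$. Note that $1/2\le R_t(X)\le3/2$ for $|X|\le1/5$.

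\begin{lemma}\label{lem_discs}
For each $t\in B$ there is a $\cC^1$-map $\Phi_t:\cdisc\times V\to\cK$, holomorphic in $\zeta\in\Delta$, with $A_t\Phi_t(\bdy\Delta\times V)\subset S$ and the following properties.
\begin{enumerate}
\item[(a)] $\|\Phi_t-\Phi_t^0\|_{\cC^1}=O(\eps)$.
\item[(b)] If $\psi\in\cC^{k+1}$, then $\Phi_t$ is of class $\cC^k$, with norm bounded independently of $t$. If $\psi$ is real analytic, so is $\Phi_t$.
\item[(c)] Let $\psi\in\cC^{k+1}$ and $G\in\cC^{k+1}(\cK;\R)$, and let $u(\cdot,s)$ be the harmonic extension of $G\circ\Phi_t(\cdot,s)|_{\bdy\Delta}$. Then $\|u\|_{\cC^k(\cdisc\times V)}\le C\|G\|_{\cC^{k+1}}$, with $C$ independent of $t$ and $G$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $s\in V$ and $\vartheta\in\R$. For a real-valued pair $(g,Y)$ in a fixed small ball of $\sW$, put
\[
W=s+i\cJ Y,\qquad X=s-\cH Y,\qquad Z=e^{i\vartheta}\zeta\exp\cJ\big(\tfrac12\log R_t(X)+g\big).
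\]
Then $(Z,W)$ extends to an analytic disc in the interior of $\cK$, and $|Z|^2=R_t(X)e^{2g}$ on $\bdy\Delta$. This disc depends real analytically on $(g,Y,s,\vartheta)$, with bounds independent of $t$. It is attached to $A_t^{-1}(S)$ if and only if
\[
g=\tfrac12\log\Big(1+\frac{E_0(Z,W)}{R_t(X)}\Big),\qquad Y=E(Z,W).
\]
By Lemma~\ref{lem_rescale}, the right sides define a $\sW$-valued map of $(g,Y,s,\vartheta)$ that is $O(\eps)$ in $\cC^1$. So there is a unique fixed point in the ball, and it is $O(\eps)$ in $\cC^1$ as a function of $(s,\vartheta)$. Let $F(s,\vartheta)\in\sW$ be the resulting disc. By the implicit function theorem, $F$ is of class $\cC^k$ if $\psi\in\cC^{k+1}$. The bounds are independent of $t$, because the linearized operator is $\id+O(\eps)$. Likewise, $F$ is real analytic if $\psi$ is.

Set $\Phi_t(\zeta,s)=F(s,0)(\zeta)$. By uniqueness, $F(s,\vartheta)(\zeta)=\Phi_t(e^{i\vartheta}\zeta,s)$, so differentiation in $\vartheta$ amounts to applying $i\zeta\bdy_\zeta$. Since the norm of $\sW$ dominates the sup norm, the maximum principle and Cauchy's estimates turn bounds on the derivatives of $F$ into bounds on those of $\Phi_t$ on $\cdisc\times V$. This gives (a) and the first half of (b). In the real analytic case, $\Phi_t$ is real analytic on $\bdy\Delta\times V$. It therefore extends holomorphically in $(\zeta,s)$ to a neighborhood of that set, and by Cauchy's formula to a neighborhood of $\cdisc\times V$.

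For (c), the map $(s,\vartheta)\mapsto\cJ(G\circ F(s,\vartheta))\in\sW$ has $\cC^k$-norm at most $C\|G\|_{\cC^{k+1}}$. The same argument applies to it, and $u$ is the real part of its holomorphic extension at $\vartheta=0$.
\end{proof}

Let $M_t=A_t\Phi_t(\cdisc\times V)$. It is a union of attached discs, so $M_t\subset M$, and $\diam M_t=O(r)$. By \eqref{eq_Lambda},
\begin{equation}\label{eq_Xi}
\Pi A_t\Phi_t=b_t+\Lambda_t\Xi_t,\qquad \Xi_t=(Z,X-TY)\circ\Phi_t=\Phi_t^0+O(\eps)\ \text{ in }\cC^1 .
\end{equation}
Hence $\Xi_t$ is an embedding with uniformly bounded inverse differential, and its image contains $0$. It follows that $M_t$ is an open subset of $M$ containing $o_t$. Moreover, $H$ has the regularity of $\Phi_t$ on $\Pi(M_t)$, up to the boundary. The interior of each disc $A_t\Phi_t(\cdisc,s)$ is a connected complex curve that is closed in $M\setminus S$. So it is a leaf of the foliation in Theorem~\ref{thm_slope}. Let $D_t$ be the closure of the leaf through $o_t$.

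\begin{prop}\label{prop_fol}
The sets $D_t$, $t\in B$, are pairwise disjoint closed embedded discs attached to $S$. Locally in $t$, they have parametrizations that depend continuously on $t$ in the sup norm. Moreover,
\[
\bigcup_{t\in B}D_t=\bigcup_{t\in B}M_t=M\setminus\Sigma .
\]
\end{prop}

\begin{proof}
On $\cK$ we have $r^{-1}(z-c(x))\circ A_t=Z+O(\eps)$ in $\cC^1$. By Lemma~\ref{lem_discs}(a), each disc of $M_t$ therefore meets $\{z=c(x)\}$ exactly once, at an interior point. So $M_t$ misses $\Sigma$, and each of its discs is $D_{t'}$ for exactly one $t'\in B$. In particular, the two unions agree, and they form an open subset of $M\setminus\Sigma$.

Any leaf whose closure meets the open set $M_t$ is one of the leaves of $M_t$. This gives disjointness. For $t'$ near $t$ we have $o_{t'}\in M_t$, so $D_{t'}=A_t\Phi_t(\cdisc,s(t'))$ with $s(t')$ continuous.

Finally, let $p_\nu\in D_{t_\nu}$, with $p_\nu\to p$ and $t_\nu\to t$. If $t\in B$, then $p\in D_t$ by continuity. If $t\in\bdy B$, then $\diam D_{t_\nu}\to0$, so $\Pi(p)=b_t$ and $p\in\Sigma$. Thus the union is also closed in the connected set $M\setminus\Sigma$.
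\end{proof}

\section{Proof of Theorem~\ref{thm_main}}\label{sec_main}

\subsection{Proof of (2) and (3)}
The first statement of (2) follows from Proposition~\ref{prop_fol}. Let $F$ be a nonconstant analytic disc attached to $S$. The function $\rho\circ\Pi$ is strictly plurisubharmonic, is nonpositive on $M$, and vanishes on $S$. Hence $F(\Delta)\subset M\setminus S$. By Theorem~\ref{thm_slope}, $F$ maps $\Delta$ into one leaf. It does so properly, and therefore onto. This proves (2).

The restriction map in (3) is injective because $M$ is connected. For surjectivity, let $U$ be a connected neighborhood of $S$, and let $\pi:\widetilde U\to\Cn$ be its envelope of holomorphy. This is a Stein Riemann domain containing $U$, so the $\hol(\widetilde U)$-hull $\widehat S_U$ of $S$ is compact. Choose $\delta>0$ such that $U$ contains the $\delta$-neighborhood of $S$, and every point $e\in\widehat S_U$ has a neighborhood that $\pi$ maps biholomorphically onto the ball of radius $\delta$ about $\pi(e)$.

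A \emph{lift} of $D_t$ is a continuous section of $\pi$ over $D_t$ that is the inclusion on $\bdy D_t$. A lift is unique, and by the maximum principle its image lies in $\widehat S_U$. Suppose that $D_t$ has a lift, and that $D_{t'}$ has a parametrization within distance $\delta$ of one of $D_t$. Then the local inverses of $\pi$ along the lift of $D_t$ give a lift of $D_{t'}$. By Proposition~\ref{prop_fol}, the set of $t$ for which $D_t$ lifts is thus open and closed in $B$, and the lifts vary continuously. For $t$ near $\bdy B$ we have $D_t\subset U$, and the inclusion is a lift.

So every $D_t$ lifts, and we obtain a continuous section of $\pi$ over $M$ that is the inclusion on $S$ and near $\Sigma$. As $M$ is compact and $\pi$ is a local biholomorphism, it extends to a holomorphic section $\sigma$ near $M$, which is the inclusion near $S$. If $f\in\hol(U)$ has the extension $\tilde f\in\hol(\widetilde U)$, then $\tilde f\circ\sigma\in\hol(M)$ agrees with $f$ near $S$. This proves (3).

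\subsection{Flattening at a CR singularity}
Let $\psi\in\cC^{2k}$ with $1\le k<\infty$, and fix $p_0\in\Sigma$.

\begin{lemma}\label{lem_flat}
For $p\in S$ near $p_0$ there are holomorphic polynomial maps $P_p:\Cn\to\C^m$ of degree at most $2k$, depending continuously on $p$, such that the $2k$-jet of $\ima P_p|_S$ at $p$ is zero and $dP_{p_0}$ has rank $m$ at $p_0$.
\end{lemma}

\begin{proof}
Choose complex affine coordinates $(\zeta,\omega',\omega)\in\C\times\C^{n-2}\times\C$, centered at $p_0$, in which $T_{p_0}S=\C\times\R^{n-2}\times\{0\}$. Then $\zeta$ and $\tau=\rea\omega'$ are coordinates on $S$. The part of the $2$-jet of $\omega|_S$ that does not involve $\tau$ has the form $a|\zeta|^2+b\bar\zeta^2+b'\zeta^2$. For $\sn$ we have $a\ne0$ and $b=0$. Since $\eps$ is small, $2|b|<|a|$ for $S$; that is, $p_0$ is nondegenerate elliptic. After dividing $\omega$ by $a$ and adding a multiple of $\zeta^2$, this part becomes a real positive definite quadratic form $q(\zeta)$.

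A nonzero real harmonic form in $\zeta,\bar\zeta$ is a product of real linear forms, so it is not divisible by $q$. By counting dimensions and induction, the forms $\ima(\beta\zeta^\mu)q^l$ with $\beta\in\C$ and $\mu+2l=d$ span all real forms of degree $d$. Order the terms of a polynomial in $(\zeta,\bar\zeta,\tau)$ first by total degree and then by degree in $\tau$. On $S$,
\begin{equation}\label{eq_triang}
\ima\big(\beta\zeta^\mu\omega^l(\omega')^\gamma\big)=\ima(\beta\zeta^\mu)\,q^l\tau^\gamma+\text{later terms}.
\end{equation}
Let $J_p$ be the real linear map that sends a holomorphic polynomial $P$ of degree at most $2k$ to the $2k$-jet of $\ima P|_S$ at $p$. The monomials in \eqref{eq_triang} with $\mu+2l+|\gamma|\le2k$ have degree at most $2k$ in the original coordinates. So $J_{p_0}$ is surjective, by triangularity.

The jet of each component of $\ima\omega'|_S$ begins in degree at least two. By \eqref{eq_triang}, it can be cancelled using monomials with $\mu+2l+|\gamma|\ge2$. The only one of these with nonzero differential at $p_0$ is $\omega$. The jet of $\ima\omega|_S$ consists of quadratic terms involving $\tau$ and terms of higher degree. It can therefore be cancelled using monomials whose differentials vanish at $p_0$. Correcting $(\omega',\omega)$ in this way, we obtain a map $P_{p_0}$ of rank $m$ at $p_0$ whose components lie in $\ker J_{p_0}$.

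In the coordinates $(\zeta,\tau)$, the map $J_p$ depends continuously on $p$. So it has a continuous right inverse $J_p'$ for $p$ near $p_0$, and we take $P_p=P_{p_0}-J_p'J_pP_{p_0}$.
\end{proof}

\subsection{Proof of (1), (4) and (5)}
Let $\psi\in\cC^{2k}$. Since $2k\ge k+1$, Section~\ref{sec_discs} shows that $H$ is of class $\cC^k$ on $\overline\Om\setminus\Pi(\Sigma)$. We claim that its derivatives of order at most $k$ have limits at $\Pi(p_0)$, for each $p_0\in\Sigma$.

Let $\pi_0$ be the orthogonal projection onto $T_{p_0}S$, which is a chart of $S$ near $p_0$. Put $G_p=\ima P_p\circ(\pi_0|_S)^{-1}$. The derivatives of $G_p$ up to order $2k$ are jointly continuous in $p$ and the point, and they vanish at $\pi_0(p)$. By Taylor's formula, $D^lG_p=o(\varrho^{2k-l})$ within distance $\varrho$ of $\pi_0(p)$ as $\varrho\to0$, for $l\le2k$ and uniformly in $p$.

Now let $a_\nu\in\overline\Om\setminus\Pi(\Sigma)$ tend to $\Pi(p_0)$, with $a_\nu\in\Pi(D_{t_\nu})$. By Proposition~\ref{prop_fol}, $r_\nu=r(t_\nu)\to0$. Choose $p_\nu\in\bdy D_{t_\nu}$, so that $p_\nu\to p_0$. The set $A_{t_\nu}(\cK)$ contains $p_\nu$, and the linear part of $A_{t_\nu}$ is $O(r_\nu)$. Therefore
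\[
\|G_{p_\nu}\circ\pi_0\circ A_{t_\nu}\|_{\cC^{2k}(\cK)}=o(r_\nu^{2k}).
\]
The map $\ima P_{p_\nu}\circ A_{t_\nu}\circ\Phi_{t_\nu}$ is harmonic in $\zeta$, and on $\bdy\Delta\times V$ it equals $G_{p_\nu}\circ\pi_0\circ A_{t_\nu}\circ\Phi_{t_\nu}$. By Lemma~\ref{lem_discs}(c), its $\cC^k$-norm is $o(r_\nu^{2k})$. By \eqref{eq_Xi} and Lemma~\ref{lem_discs}(b), the derivatives of order $l\le k$ of the inverse of $\Pi A_{t_\nu}\Phi_{t_\nu}$ are $O(r_\nu^{-2l})$. Hence the map
\[
u_\nu(z,x)=\ima P_{p_\nu}\big(z,x+iH(z,x)\big)
\]
satisfies
\begin{equation}\label{eq_est}
D^lu_\nu(a_\nu)=o(r_\nu^{2k-2l})=o(1),\qquad 0\le l\le k .
\end{equation}

Write $N_p=\ima P_p$, regarded as a function of $a=(z,x)$ and $y$. The matrices $DH(a_\nu)$ are bounded. By \eqref{eq_est} with $l=1$, any limit point $L$ of them satisfies $\bdy_aN_{p_0}+\bdy_yN_{p_0}L=0$ at $p_0$. Since $dN_{p_0}$ has real rank $m$ at $p_0$, the matrix $\bdy_yN_{p_0}(p_0)$ is invertible. By the chain rule, $D^lu_\nu$ is the sum of $\bdy_yN_{p_\nu}D^lH$ and a universal polynomial in the derivatives of $N_{p_\nu}$ and the lower derivatives of $H$. Induction on $l$ and \eqref{eq_est} now show that $D^lH(a_\nu)$ converges for $l\le k$, to a limit determined by $P_{p_0}$. This proves the claim.

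As $\Om$ is convex, we conclude that $H\in\cC^k(\overline\Om)$. Let $j(a)$ be the point of $M$ over $\Theta(a)$. Then $j:\bn\to M$ is a $\cC^k$-diffeomorphism that extends $\id+\psi$. Since $H=h$ on $\bdy\Om$ and $H$ has Lipschitz constant $O(\eps)$, we have $\|j-\id\|_{\cC^1}=O(\eps)$. The case $k=1$ gives (1). No smallness depending on $k$ was used, so (4) follows, including the case $k=\infty$.

Finally, let $\psi$ be real analytic. Then $M\setminus\Sigma$ is real analytic up to its boundary, by Lemma~\ref{lem_discs}(b). At $p\in\Sigma$, the manifold in Theorem~\ref{thm_Hu} lies in $\widehat S=M$. By invariance of domain it is a neighborhood of $p$ in $M$. This proves (5).\qed

\section{Counterexamples}\label{sec_counter}

\subsection{Proof of Theorem~\ref{thm_counter}(1)}
Put $\xi=x_1+ix_2$. The sphere $S_\tau$ is the graph over $\sn$ of the polynomial map $h$ with $h_1+ih_2=i\tau z^{10}\bar\xi$ and $h_3=\dots=h_m=0$. It lies in the boundary of
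\[
D=\{|z|^2+|x|^2+\delta|y-h(z,x)|^2<1\},
\]
which is the image of an ellipsoid under a diffeomorphism of $\Cn$. With $a=(z,x)$, the Hessian of the defining function is
\[
2|\dot a|^2+2\delta|\dot y-Dh\,\dot a|^2-2\delta\,(y-h)\cdot D^2h(\dot a,\dot a).
\]
On $\overline D$ we have $|a|\le1$ and $|y-h|\le\delta^{-1/2}$, so the last term is $O(\delta^{1/2})|\dot a|^2$. Thus $D$ is strongly convex for small $\delta>0$.

The matrix $T=h_x$ is symmetric, so \eqref{eq_lambda} applies. It preserves the $(x_1,x_2)$-plane, where $T^2=\beta^2\id$ with $\beta=\tau|z|^{10}$. Also $h_z=5i\tau z^9\bar\xi\,(1,-i,0,\dots,0)$. With $\rho=|z|^2+|x|^2-1$, we get
\[
\lambda=2\bar z+\frac{4i}{1+\beta^2}\,(x+iTx)\cdot h_z .
\]
We have $|x_1-ix_2|=|\xi|$ and $|(Tx)_1-i(Tx)_2|=\beta|\xi|$. Since $|\xi|^2\le1-|z|^2$ on $\sn$,
\[
|\lambda-2\bar z|\le2|z|\cdot\tau\cdot10|z|^8(1-|z|^2)\cdot\frac{1+\beta}{1+\beta^2}.
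\]
Now $10|z|^8(1-|z|^2)\le0.8192$ and $(1+\beta)/(1+\beta^2)\le(1+\sqrt2)/2$, and the product of these bounds is less than $0.99$. So for $\tau\le1.01$, $\lambda$ vanishes on $\sn$ exactly where $z=0$. At these points $S_\tau$ has the same $2$-jet as $\sn$, so they are nondegenerate elliptic.\qed

\subsection{Proof of Theorem~\ref{thm_counter}(2)}
Let $S=S_1$ and $v=w_1-iw_2$. The proof rests on the following estimate.

\begin{lemma}\label{lem_pinch}
On $\widehat S$ we have $\rea Q(w)\ge0$ and $(1-|z|^{10})|v|\le2(\rea Q(w))^{3/4}$.
\end{lemma}

\begin{proof}
Put $\mu=1-|z|^{20}$. On $S$ we have $0\le\mu\le10(1-|z|^2)=10|x|^2$, and
\[
\rea Q=\mu|\xi|^2+x_3^2+\dots+x_m^2\ge\mu|x|^2\ge\mu^2/10 .
\]
Hence $\mu|\xi|=\mu^{1/2}(\mu|\xi|^2)^{1/2}\le2(\rea Q)^{3/4}$ on $S$. Also $v=\bar\xi+\bar z^{10}\xi$ on $S$. So for $|c|=1$,
\[
\ima\big[(c+\bar cz^{10})v\big]=\ima(c\bar\xi)+|z|^{20}\ima(\bar c\xi)=\mu\ima(c\bar\xi).
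\]
Thus the map $\big(\ima[(c+\bar cz^{10})v],\ \rea Q\big)$ sends $S$ into the closed convex set
\[
\{(s_1,s_2)\in\R^2:s_2\ge0,\ |s_1|\le2s_2^{3/4}\}.
\]
Its components are real parts of holomorphic polynomials, so it sends $\widehat S$ into the same set. At a given point of $\widehat S$, choose $c$ with $cv=i|v|$. Then $\ima[(c+\bar cz^{10})v]\ge(1-|z|^{10})|v|$, which proves the lemma.
\end{proof}

Suppose that $N$ is a compact $\cC^1$-manifold with boundary, and that $\iota:N\to\widehat S$ is a $\cC^1$-map such that $\iota^{-1}(S)=\bdy N$ and $\iota|_{\bdy N}$ is a diffeomorphism onto $S$. We derive a contradiction.

Since $N$ does not retract onto $\bdy N$, the image of $\Pi\circ\iota$ contains the open unit ball. So for each $z\in\Delta$ there is a point $e_z\in N$ with $\Pi\iota(e_z)=(z,0)$. At $\iota(e_z)$ we have $0\le\rea Q=-|y|^2$, and hence $w=0$. Near $e_z$, Lemma~\ref{lem_pinch} gives $|v\circ\iota|\le C_z|w\circ\iota|^{3/2}$. Therefore $d(v\circ\iota)=0$ at $e_z$.

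Let $z\to1$, and let $e$ be a limit point of the $e_z$. Then $\iota(e)=(1,0)\in S$, so $e\in\bdy N$. By continuity, $d(v\circ\iota)=0$ at $e$, and so $dv$ vanishes on $T_{(1,0)}S$. But the curve in $S$ with $x=(s,0,\dots,0)$ and $z=\sqrt{1-s^2}$ has $v=2s+O(s^3)$. This contradiction proves the first statement of (2).

For the second, let $\iota:N\to\Cn$ be a compact immersed Levi-flat manifold with boundary $S$. All we use is that a complex curve in $N$ passes through each interior point. A strictly plurisubharmonic function then cannot attain its maximum over $N$ at an interior point. Applying this to $|P|^2+\eta(|z|^2+|w|^2)$, with $P$ a polynomial and $\eta\to0$, we get $\iota(N)\subset\widehat S$. Applying it to $|z|^2+|x|^2$, we get $\iota^{-1}(S)=\bdy N$. We have just shown that this is impossible.\qed

\begin{remark}
For $1<\tau\le1.01$ the attached discs actually cross. If $r,s>0$ satisfy $\tau r^{10}=1$ and $r^2+s^2=1$, then the three discs $\zeta\mapsto(\zeta,0,\dots,0)$ and $\zeta\mapsto(r\zeta,\pm is\zeta^5,\pm s\zeta^5,0,\dots,0)$ are attached to $S_\tau$, and all pass through the origin.
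\end{remark}

\subsection{Proof of Proposition~\ref{prop_sharp}}
Write $x=(x',x_m)$. In (1) and (2) we take $\psi=(0,\dots,0,g(1-x_m))$ for a function $g$ of one variable. Then $S$ bounds the flat discs on which $w$ is constant, so that
\begin{equation}\label{eq_flatdiscs}
\widehat S\supset\{(z,x',x_m+g(1-x_m)):(z,x)\in\bn\}.
\end{equation}

(1) Choose $g_0\in\cC_c^\infty((1,2);\C)$ such that the curve $s\mapsto g_0(s)-s$ contains a Jordan loop, and let $g(s)=\delta g_0(s/\delta)$. On the support of $\psi$, the gradient of $x_m$ along $\sn$ is $O(\delta^{1/2})$. Hence $\|\psi\|_{\cC^1}=O(\delta^{1/2})$ and $\|\psi\|_{\cC^2}=O(1)$, so $\psi\to0$ in $\cC^{1,\alpha}$ as $\delta\to0$. By \eqref{eq_flatdiscs}, $\widehat S$ contains the product of $\{|z|^2+|x'|^2<\delta\}$ with a Jordan curve in the $w_m$-plane. It therefore contains the product with the interior of this curve, which has dimension $n+2$.

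(2) Let $g(s)=i\delta s^{k-(1-\alpha)/2}$ with $\delta>0$ small. Near the pole $x_m=1$ of $\sn$, the function $1-x_m$ is a smooth positive multiple of $|z|^2+|x'|^2$. So $\psi\in\cC^{2k-1,\alpha}$. By \eqref{eq_flatdiscs} and Section~\ref{subsec_graph}, $M$ is the graph over $\bn$ of $\big(0,\dots,0,\delta(1-x_m)^{k-(1-\alpha)/2}\big)$. This map is of class $\cC^1$ but not $\cC^k$, and so $M$ is not $\cC^k$-smooth.

(3) Let $S$ be the graph over $\sn$ of $h=(x_2,\,-x_1+\delta|z|^2,\,0,\dots,0)$. The argument for \eqref{eq_barrier} gives
\[
|y-y'|\le|x-x'|+4\delta(|x-x'|+|z-z'|)
\]
for $(z,w)\in S$ and $(z',w')$ in the convex hull of $S$. So \eqref{eq_slope} holds for some $K$ if $1+4\delta<\kappa$. The discs $\zeta\mapsto(0,\zeta,-i\zeta,0,\dots,0)$ and $\zeta\mapsto(\zeta,0,i\delta,0,\dots,0)$ are attached to $S$. Their centers are distinct points of $\widehat S$ lying over the origin of $\C\times\R^m$.\qed

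\begin{remark}
The $\cC^1$-estimate in Theorem~\ref{thm_main}(1) cannot be upgraded to $\cC^2$-closeness of $j$ to $\id$, even for $\cC^3$-small $\psi$. Take $g(s)=i\delta^{7/4}g_0(s/\delta)$ above, with $g_0\in\cC_c^\infty((1,2))$ real and nonzero. Then $\|\psi\|_{\cC^3}=O(\delta^{1/4})$, while the curvature of $M$ is of order $\delta^{-1/4}$. Accordingly, part (3) of the main theorem in the arXiv version of \cite{GW} should be read with the $\cC^1$-norm, which is what its proof provides.
\end{remark}

\end{document}
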